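\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}\newcommand{\fr}{\mathfrak r}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}\newcommand{\cV}{\mathcal V}
\newcommand{\sD}{\mathsf D}\newcommand{\sS}{\mathsf S}
\newcommand{\bG}{\mathbf G}\newcommand{\eps}{\varepsilon}
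\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{Asymptotics for the large sieve with fixed order characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq3$. We prove an asymptotic formula for the best constant in the large sieve for $n$-th order Hecke characters, over any number field containing the $n$-th roots of unity and in all ranges of the lengths $A,B$. When $A=o(B^2)$ and $B=o(A^2)$, the constant is asymptotic to the largest of $n-2$ monomials $c_kA^{1-k/n}B^{(k+1)/n}$. We evaluate the first and last coefficients as Euler products. In particular, we find the exact leading constant in Heath-Brown's cubic large sieve.
\end{abstract}

\maketitle

\section{Introduction}

By Heath-Brown's quadratic large sieve \cite{HB95}, the matrix of Jacobi symbols indexed by odd squarefree $a\leq A$ and $b\leq B$ has squared norm $O_\eps((AB)^\eps(A+B))$. For symbols of order $n\geq3$, the bias of Gauss sums obstructs such a bound. De Faveri \cite{dF} recently proved an upper bound with the conjectured exponents for every $n$. Here we replace it by an asymptotic formula.

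\subsection{Results}

Fix $n\geq3$ and a number field $K$ containing the $n$-th roots of unity. Fix a finite set $S$ of finite places, including those above $n$, for which the $S$-integers have class number one. Let $\chi_\fa$ be the $n$-th order Hecke characters of \cite{FHL}, indexed by ideals prime to $S$, as in \cite[\S2]{dF}. All constants may depend on these data. Writing $N$ for the norm, put
\[
\Theta_n(A,B):=\sup_{\|z\|_2=1}\ \sum_{N\fa\leq A}\Big|\sum_{N\fb\leq B}z_\fb\chi_\fa(\fb)\Big|^2,
\]
where $\fa,\fb$ are $n$-th power free and prime to $S$. Define $\Xi_n(A,B)$ in the same way with squarefree ideals, and set
\[
\Delta(A,B):=A+B+A^{1-1/n}B^{2/n}+A^{2/n}B^{1-1/n}.
\]

Heath-Brown \cite{HB00} for $n=3$, and Blomer, Goldmakher, and Louvel \cite{BGL} in general, showed that $\Xi_n\ll_\eps(AB)^\eps(A+B+(AB)^{2/3})$. The main theorem of \cite{dF} is
\begin{equation}\label{eq:dF}
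\Theta_n(A,B)\ll_\eps(AB)^\eps\Delta(A,B).
\end{equation}
De Faveri, Dunn, and Hoffstein \cite{DDH} had conjectured that $\Xi_n=(AB)^{o(1)}\Delta$. They proved $\Xi_n\gg_\eps(AB)^{-\eps}\Delta$ over $\mathbb Q(\zeta_n)$ for $n=3,4$; the cubic case was known under GRH by Dunn and Radziwi{\l}{\l} \cite{DR}. Xu and Sang \cite{XS} obtained this lower bound for $n=6$ over $\mathbb Q(\zeta_3)$. For quadratic characters, Jiang, Lau, and Tang \cite{JLT} removed the factor $(AB)^\eps$ on dyadic intervals.

We treat both norms together. Let $m\in\{2,n\}$, and write $\cL=\Xi_n$ if $m=2$ and $\cL=\Theta_n$ if $m=n$. Let $\zeta^S$ be the zeta function of $K$ without its factors at $S$, and let $\rho$ be its residue at $1$.

\begin{theorem}[Asymptotic formula]\label{thm:main}
Let $n\geq3$.
\begin{enumerate}
\item There are constants $c_1,\dots,c_{n-2}>0$ such that
\[
\cL(A,B)\sim\max_{1\leq k\leq n-2}c_kA^{1-k/n}B^{(k+1)/n}\qquad\text{as }\min(A^2/B,\,B^2/A)\to\infty.
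\]
\item There is a continuous function $\Phi:[0,\infty)\to(0,\infty)$, with $\Phi(0)=\rho/\zeta^S(m)$, such that
\[
\cL(A,B)\sim\Phi(H)A\qquad\text{as }A\to\infty\text{ and }B^2/A\to H.
\]
The same holds with the roles of $A$ and $B$ exchanged, for a function $\Phi^*$.
\end{enumerate}
\end{theorem}

These cases cover the whole range, since every sequence with $\max(A,B)\to\infty$ has a subsequence in one of them. The monomials with $2\leq k\leq n-3$ do not appear in \eqref{eq:dF} or in the conjecture. They have the same order as the other two when $A\asymp B$.

\begin{theorem}[The outer coefficients]\label{thm:constant}
For $q>1$, let $\beta(q)$ be the largest eigenvalue of
\begin{equation}\label{eq:two}
\begin{pmatrix}a_q&q^{-1/2}\\q^{-1/2}&q^{-1}\end{pmatrix},\qquad a_q:=\frac{1-q^{-\min(m,n-1)}}{1-q^{-1}}.
\end{equation}
Let $\sS$ be the matrix of local gamma factors in \eqref{eq:S}, indexed by the finite group $R$ of \S\ref{sec:char}. Then
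\[
c_1=\frac{n\rho^2}{2(n-1)}\cdot\frac{\|\sS\|}{|R|}\prod_{\fp\notin S}\Big(1-\frac1{N\fp}\Big)^2\beta(N\fp).
\]
The same formula for the transposed symbol $\chi_\fb(\fa)$ gives $c_{n-2}$.
\end{theorem}

This determines every coefficient when $n\leq4$. The remaining $c_k$, and $\Phi(H)$ for $H>0$, arise as norms of limiting operators. We do not obtain closed forms for them.

\subsection{Some consequences}

\begin{corollary}[Cubic large sieve]\label{cor:cubic}
Consider the symbols $(a/b)_3$ for squarefree $a,b\equiv1\pmod3$ in $\mathbb Z[\zeta_3]$. If $A=o(B^2)$ and $B=o(A^2)$, for instance if $A=B\to\infty$, then
\[
\Xi_3(A,B)\sim\frac{(2\pi)^{10/3}(AB)^{2/3}}{972\,\Gamma(2/3)^2}\prod_{\fp\nmid3}\Big(1-\frac1{N\fp}\Big)^2\Big(\frac{1+\sqrt{1+4/N\fp}}2\Big)^2.
\]
\end{corollary}

Theorem \ref{thm:main} also gives $\Xi_n\asymp\Theta_n\asymp\Delta$ for all $A,B\geq1$. So \eqref{eq:dF} holds with $\eps=0$, and the conjecture of \cite{DDH} holds for every $n$ and $K$.

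\subsection{Discussion of the main ideas}

\subsubsection{An exact Poisson formula}
The recursion in \cite{dF}, which goes back to Heath-Brown, alternates Poisson summation with the removal of $n$-th powers. We keep both steps. For an asymptotic formula, however, we cannot afford to estimate away common factors and coupled root numbers. We therefore embed $(\chi_\fa(\fb))$ in a larger matrix $T$, whose indices carry a partition at each prime in place of an exponent. Poisson summation becomes an exact identity between $T^*T$ and $TT^*$.

The simplest of our local weights is the self-dual function $\mathbf 1_{p\nmid d}+p\mathbf 1_{p^2\mid d}$ used in \cite{JLT}. In general the local matrix is a fermionic creation operator twisted by Gauss sums. It was suggested by the theory of multiple Dirichlet series and metaplectic Whittaker functions \cite{BBF,BBBG}, but we use no result from that theory.

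\subsubsection{Where the monomials come from}
After normalization, and as $A\asymp B\to\infty$, the identity has the rough shape
\[
T^*T=V+\frac AB\,TT^*.
\]
Here $V$ comes from $n$-th powers in the dual sum and has size $A^{1-1/n}B^{2/n}$. Its range lies in a space $\cH_1$ spanned by twisted Gauss sums, the test vectors of \cite{DR,DDH}. Applying $T$ repeatedly gives orthogonal spaces $\cH_2,\cH_3,\dots$, and the identity determines all inner products in them. The space $\cH_k$ produces the $k$-th monomial. The recursion then shows that $T$ vanishes on the complement of these spaces.

\section{Background}

All ideals are prime to $S$. We write $\fp$ for a prime and always put $q=N\fp$.

\subsection{The characters}\label{sec:char}

The construction in \cite[\S2]{dF} provides a quotient $R$ of a ray class group, killed by $n$, with class map $\fa\mapsto[\fa]$. It also provides a homomorphism $\fa\mapsto a\in K^\times/K^{\times n}$ such that $\chi_\fa(\fb)=(a/\fb)_n$ for coprime $\fa,\fb$. We have $\ord_\fp a\equiv\ord_\fp\fa\pmod n$, and $a$ is an $n$-th power at each place of $S$ if $[\fa]=1$.

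The reciprocity law \cite[Exercise 2]{CF} gives $\chi_\fa(\fb)=\alpha(\fa,\fb)\chi_\fb(\fa)$. Here $\alpha$, the product of the Hilbert symbols of $a,b$ at $S$, is a skew-symmetric bicharacter of $R$. From $(a,a)_v=(-1,a)_v$ and the product formula,
\[
\sigma_\fp:=\alpha(\fp,\fp)=(-1/\fp)_n\in\{\pm1\}.
\]
Define a bimultiplicative symbol on fractional ideals by $\{\fp,\fp'\}=\chi_\fp(\fp')$ for $\fp\neq\fp'$ and $\{\fp,\fp\}=1$. Then
\begin{equation}\label{eq:recip}
\{\fa,\fb\}=\alpha(\fa,\fb)\{\fb,\fa\}\prod_\fp\sigma_\fp^{\ord_\fp\fa\cdot\ord_\fp\fb}.
\end{equation}

Let $\omega_\fb$ be the id\`ele class character attached to $\alpha(\cdot,\fb)\chi_\fb(\cdot)$. It is multiplicative in $\fb$ and trivial at the infinite places, which are complex. Its components at $S$ depend only on $[\fb]$. The $\fp$-component $\xi_\fp$ of $\omega_\fp$ has exact order $n$ on units, so $\xi_\fp(-1)=\sigma_\fp$. The $\fp$-component of $\omega_\fb$ is $\xi_\fp^{\ord_\fp\fb}$ times the unramified character with value $\{\fp,\fb\}$ at a uniformizer.

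For $Q\geq1$, the \emph{$Q$-class} of $\fb$ consists of $[\fb]$ and the values $\{\fp,\fb\}$ for $q\leq Q$. On ideals with no prime factor of norm at most $Q$, a nontrivial character of the group of $Q$-classes is a nontrivial Hecke character. So these ideals are equidistributed in $Q$-classes, and the same is true of the $m$-th power free ones.

All of this also holds for the transposed symbol $\chi_\fb(\fa)$, with $\bar\alpha$ in place of $\alpha$.

\subsection{Root numbers}

As the $S$-integers have class number one, we can fix an additive character of $\mathbb A_K/K$ whose conductor is the local ring of integers at every $\fp\notin S$. Let $g_\fp(\ell)$ be the local root number of $\xi_\fp^\ell$. Then $|g_\fp(\ell)|=1$ and $g_\fp(-\ell)=\sigma_\fp^\ell\overline{g_\fp(\ell)}$.

Let $\omega=\psi\omega_\fb$, where $\psi$ is a character of $Q$-classes and $\fb=\prod_{q>Q}\fp^{\ell_\fp}$. Let $L_Q(s,\omega)$ be its Euler product over $q>Q$, and put $X_\fp=\psi(\fp)\{\fp,\fb\}$. Tate's functional equation \cite[Chapter XV]{CF} reads
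\begin{equation}\label{eq:Tate}
L_Q(s,\omega)=\gamma_Q(s,\omega)L_Q(1-s,\bar\omega)\prod_{n\nmid\ell_\fp}g_\fp(\ell_\fp)X_\fp q^{1/2-s}.
\end{equation}
Here $\gamma_Q$ is the product of the local gamma factors at infinity, at $S$, and at $q\leq Q$. It depends only on $\psi$ and the $Q$-class of $\fb$. In $\Re s<1$ it is holomorphic, grows polynomially in vertical strips, and vanishes at $s=0$. Also $L_Q(0,\omega)=0$, since $K$ is totally complex and $S\neq\emptyset$. We set
\begin{equation}\label{eq:S}
\sS:=\Big(\alpha(\fb\fb',\fb)\,\gamma_1\big(1-\tfrac1n,\omega_{\fb/\fb'}\big)\Big)_{[\fb],[\fb']\in R}.
\end{equation}

\subsection{Partitions}\label{sec:part}

Encode a partition $\mu$ of size $|\mu|$ by the set $\cM(\mu)=\{\mu_i-i:i\geq1\}\subset\mathbb Z$. Let $r(x)$ count the elements of $\cM(\mu)$ greater than $x$. For $x\notin\cM(\mu)$, define $\lambda=\mu^{+x}$ by $\cM(\lambda)+1=\cM(\mu)\cup\{x\}$. With $r=r(x)$, this means
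\[
\lambda=(\mu_1-1,\dots,\mu_r-1,\,x+r,\,\mu_{r+1},\dots),\qquad|\lambda|=|\mu|+x.
\]
We say that $\lambda$ lies \emph{above} $\mu$. Each of the two is determined by its size and the other. Put
\begin{equation}\label{eq:e}
e(\lambda,\mu):=|\mu|-r=|\lambda|-(x+r),\qquad\text{so that}\quad0\leq e(\lambda,\mu)\leq\min(|\lambda|,|\mu|).
\end{equation}
The number $x+r$ counts the integers below $x$ that are not in $\cM(\mu)$. Hence conjugation of partitions reverses the relation ``above'' and preserves $e$.

Distinct $\mu,\mu'$ have a common partition above them, or a common partition below them, exactly when
\begin{equation}\label{eq:adj}
\cM(\mu)=\cM_0\sqcup\{y\},\qquad\cM(\mu')=\cM_0\sqcup\{x\}.
\end{equation}
These partitions are then unique: they are $\lambda=\mu^{+x}=\mu'^{+y}$, and the $\nu$ with $\cM(\nu)=\cM_0+1$. Moreover $|\mu|-|\mu'|=y-x$.

Call $\mu$ a \emph{core} if $\cM(\mu)-n\subset\cM(\mu)$; these are the usual $n$-cores. We need three facts.
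\begin{enumerate}
\item[(C1)] Partitions of size less than $n$ are cores. Indeed, moving an element of $\cM(\mu)$ down by $n$ reduces the size by $n$.
\item[(C2)] If distinct cores satisfy \eqref{eq:adj}, then $n\nmid y-x$. Otherwise the set containing $\max(x,y)$ would contain $\min(x,y)$.
\item[(C3)] At most one core $\hat\kappa$ lies above a non-core $\kappa$, and $e(\hat\kappa,\kappa)\leq|\kappa|-1$. Indeed, if $y\in\cM(\kappa)$ and $y-n\notin\cM(\kappa)$, then the added element must be $y-n$, and $r\geq1$.
\end{enumerate}

\section{An enlarged matrix and its functional equation}

\subsection{The local matrix}

Drop the subscript $\fp$ from $\sigma$ and $g$. Put
\[
T_\fp(\mu^{+x},\mu):=q^{e(\mu^{+x},\mu)/2}\,\sigma^{\binom x3}\prod_{y\in\cM(\mu),\ y>x}\sigma^{\binom{y-x}2}\,\overline{g(y-x)},
\]
and $T_\fp(\lambda,\mu)=0$ if $\lambda$ is not above $\mu$. For cores $\mu,\mu'$ of sizes $j,j'$, let $\ell=j-j'$ and
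\[
U(t):=\sum_\lambda T_\fp(\lambda,\mu)\overline{T_\fp(\lambda,\mu')}\,t^{|\lambda|},\qquad
D(u):=\sum_\nu\overline{T_\fp(\mu,\nu)}T_\fp(\mu',\nu)(\sigma^\ell u)^{|\nu|}.
\]

\begin{lemma}[Local functional equation]\label{lem:local}
Let $tu=1/q$. If $\mu=\mu'$, then $(1-t)U(t)$ and $(1-u)D(u)$ are polynomials, each with value $1$ at $1/q$, and
\begin{equation}\label{eq:diag}
(1-t)U(t)=(q^{1/2}t)^{2j}(1-u)D(u).
\end{equation}
If $\mu\neq\mu'$, then either $U=D=0$, or $n\nmid\ell$ and $U,D$ are monomials with
\begin{equation}\label{eq:off}
g(\ell)q^{1/2}t\,U(t)=\sigma^{j\ell}(q^{1/2}t)^{j+j'}D(u).
\end{equation}
\end{lemma}

\begin{proof}
Suppose $\mu=\mu'$. Let $\Sigma_0$ and $\Sigma_1$ be the sums of $q^{-r(x)}t^x$ over $x\notin\cM(\mu)$ and $x\in\cM(\mu)$ respectively. They have geometric tails, so they define rational functions. Removing $y$ from $\cM(\mu)$ gives a partition of size $j-y-1$. Hence $U=(qt)^j\Sigma_0$ and $D=t^{1-j}\Sigma_1$, and \eqref{eq:diag} becomes
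\[
(1-t)\Sigma_0+(q^{-1}-t)\Sigma_1=0.
\]
The term of index $x$ on the left is $f(x-1)-f(x)$, where $f(x)=q^{-r(x)}t^{x+1}$. For large $J$, the terms $-J<x\leq J$ sum to $f(-J)-f(J)$, and the two tails sum to $f(J)$ and $-f(-J)$. This proves \eqref{eq:diag}.

As $x$ runs over the complement of $\cM(\mu)$, the number $x+r(x)$ runs over $0,1,2,\dots$. Thus $(1-t)U(t)=1$ at $t=1/q$. Its value at $t=1$ is $q^j$, which gives the claim for $D$.

Now suppose $\mu\neq\mu'$. We may assume \eqref{eq:adj}, so $n\nmid\ell$ by (C2). Conjugating the coefficients of \eqref{eq:off} exchanges $\mu$ and $\mu'$, so we may also assume $\ell=y-x>0$. We have $|\lambda|=j+x$ and $|\nu|=j-y-1$, while $\mu=\nu^{+(y+1)}$ and $\mu'=\nu^{+(x+1)}$.

Let $r_0(\cdot)$ be the counting function of $\cM_0$. Up to phases, both sides of \eqref{eq:off} equal $q^{(j+j'-r_0(x)-r_0(y))/2}t^{|\lambda|+1}$. The phases coming from $\cM_0$ agree on the two sides, and $g(\ell)$ cancels the Gauss sum coming from $y$ in $T_\fp(\lambda,\mu)$. The remaining signs agree because, modulo $2$,
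\[
\binom\ell2+\binom x2-\binom y2=-x\ell\equiv\ell(y+1)\equiv\ell(j+|\nu|).\qedhere
\]
\end{proof}

\subsection{The global matrix}\label{sec:global}

Let $\cP$ be the set of families $\mu=(\mu_\fp)$ of partitions, almost all empty. We call $\mu_\fp$ the \emph{label} at $\fp$. Let $\cC\subset\cP$ consist of the families of cores. The ideal of $\mu$ is $\prod\fp^{|\mu_\fp|}$, and $N\mu$ is its norm. We always write $\fa,\fb,\fb',\fh$ for the ideals of $\lambda,\mu,\mu',\nu$. Define
\[
\eta(\mu):=\{\fb,\fb\},\qquad T(\lambda,\mu):=\overline{\eta(\lambda)}\,\{\fa,\fb\}\prod_\fp T_\fp(\lambda_\fp,\mu_\fp).
\]
Let $T_Q$ be the submatrix with empty labels at all $q\leq Q$.

The partitions above $(1^j)$ are $\emptyset$, with $e=0$, and $(x,1^j)$ for $x\geq1$, with $e=j$. So the rows with labels $(\ord_\fp\fa)$ and the columns with labels $(1^{\ord_\fp\fb})$ form the matrix $(\chi_\fa(\fb))$, up to unimodular factors on rows and columns. By (C1), the $m$-th power free ideals correspond to members of $\cC$.

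A \emph{local function} is a bounded function of the $Q$-class and the labels at $q\leq Q$, for some $Q$. A \emph{local operator} is a product of multiplications by local functions and of partial isometries that replace one given label at one prime by another. We use two observations repeatedly.

\emph{Blocks.} Prescribe row labels $\kappa$ and column labels $\kappa'$ at finitely many primes. By bimultiplicativity, the resulting block is $T(\kappa,\kappa')$ times the block with empty labels there, up to unimodular local functions on rows and columns.

\emph{Counting.} A family splits into a squarefree ideal and a family $\kappa$ with no label of size $1$, and $\sum_\kappa1/N\kappa<\infty$. Hence there are $O(Y)$ families of norm at most $Y$, and every local function has a mean value on $\cC$.

\subsection{Poisson summation formula}

Below, $F$ is smooth and compactly supported on $[0,\infty)$, and constant near $0$. Its Mellin transform $\widehat F$ has at most a simple pole, at $0$.

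\begin{prop}[Poisson summation]\label{prop:Poisson}
Let $\psi$ be a character of $Q$-classes, and let $\mu,\mu'\in\cC$ have empty labels at $q\leq Q$. Then
\begin{multline*}
\sum_\lambda\psi(\fa)F\Big(\frac{N\lambda}A\Big)T_Q(\lambda,\mu)\overline{T_Q(\lambda,\mu')}=\mathbf 1_{\psi=1,\,\mu=\mu'}\,\rho\widehat F(1)A\prod_{q\leq Q}(1-q^{-1})\\
+\frac{\alpha(\fb\fb',\fb)\psi(\fb\fb')}{2\pi i}\int_{(2)}\widehat F(1-w)\gamma_Q(1-w,\psi\omega_{\fb/\fb'})A^{1-w}N(\fb\fb')^{w-1/2}\mathcal D(w)\,dw,
\end{multline*}
where $\mathcal D(w)=\sum_\nu\overline{\psi(\fh)\alpha(\fh,\fb/\fb')T_Q(\mu,\nu)}\,T_Q(\mu',\nu)N\nu^{-w}$. The sums over $\lambda$ and $\nu$ are not restricted to cores.
\end{prop}

\begin{proof}
Put $\omega=\psi\omega_{\fb/\fb'}$, $X_\fp=\psi(\fp)\{\fp,\fb/\fb'\}$, $t=X_\fp q^{-s}$ and $u=1/(qt)$. The Dirichlet series for the left side is $\mathcal U(s)=\prod_{q>Q}U(t)$. If some factor vanishes identically, both sides are zero. Otherwise $\mathcal U(s)$ is $L_Q(s,\omega)$ times a Dirichlet polynomial, and \eqref{eq:Tate} with Lemma \ref{lem:local} gives
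\[
\mathcal U(s)=\gamma_Q(s,\omega)\prod_{q>Q}\sigma^{j\ell}(q^{1/2}t)^{j+j'}D(u).
\]
By \eqref{eq:recip} and its consequence $\prod\sigma^{j}=\alpha(\fb,\fb)$,
\[
\prod\sigma^{j\ell}X_\fp^{j+j'}=\alpha(\fb\fb',\fb)\psi(\fb\fb')\eta(\mu)\overline{\eta(\mu')},\qquad\eta(\mu)\overline{\eta(\mu')}\prod D(u)=\mathcal D(1-s).
\]
Apply Mellin inversion, move to $\Re s=-1$, and put $w=1-s$. There is no pole at $s=0$. A pole at $s=1$ requires $\omega=1$, hence $\mu=\mu'$ and $\psi=1$, and Lemma \ref{lem:local} gives its residue.
\end{proof}

\begin{remark}[Duality]\label{rem:dual}
For $Q=1$, $\psi=1$ and $[\fb]=[\fb']$, the functional equation above is symmetric in $\mathcal U$ and $\mathcal D$. So in this case the proposition also holds for $T^*$. This case suffices for upper bounds, after splitting into classes. Also, conjugating partitions preserves cores and turns the matrix of absolute values $|T|$ into its transpose. Hence the upper bounds of \S\S\ref{sec:apply}--\ref{sec:sqfull} hold for $T^*$, with the same proofs.
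\end{remark}

\section{Estimating the dual sum}\label{sec:apply}

We also write $N$ and $\psi$ for the corresponding multiplication operators. Between fixed $Q$-classes, the integral in Proposition \ref{prop:Poisson} is the matrix of a \emph{dual operator}
\begin{equation}\label{eq:D}
\sD=\frac1{2\pi i}\int_{(2)}\Psi(w)A^{1-w}\,N^{w-1/2}\,T_Q\,\psi'N^{-w}\,T_Q^*\,N^{w-1/2}\,dw.
\end{equation}
Here $\psi'$ is a character of $Q$-classes. The function $\Psi$ is independent of $A$, holomorphic in $\Re w>0$, and rapidly decreasing in vertical strips.

For $\cV\subset\cP$, let $\sD[\cV]$ be the part of $\sD$ with inner index $\nu\in\cV$. Let $\Omega_\cV(X,Y)$ be the squared norm of $T$ with rows in $\cC$ of norm at most $X$ and columns in $\cV$ of norm at most $Y$. Put $\Omega=\Omega_\cC$. Define $\Omega^\cP$ like $\Omega$, but with rows in $\cP$.

\begin{lemma}[Dual operators]\label{lem:dual}
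Let $L\geq1$ and $W(Y)=\max(1,Y/Z)^3$, where $1\leq Z\leq\infty$. Suppose that $\Omega_\cV(X,Y)\leq M\max(X,LY)Y^{1/n}W(Y)$ for all $X,Y\geq1$. If $B_1,B_2\leq B\leq A/L$, then the block $N\mu\leq B_1$, $N\mu'\leq B_2$ of $\sD[\cV]$ has norm
\[
\ll_\Psi MW(B)A^{1-1/n}(B_1B_2)^{1/n}.
\]
\end{lemma}

\begin{proof}
Use smooth dyadic partitions to localize $N\mu,N\mu',N\nu$ at $X_1,X_2,Y$, and put $\tau=AY/(X_1X_2)$. Move the contour to $\Re w=1/(2n)$ if $\tau\leq1$, and to $\Re w=5$ otherwise. By Cauchy--Schwarz, this piece has norm
\begin{equation}\label{eq:piece}
\ll\frac A{\sqrt{X_1X_2}}\min(\tau^{-1/(2n)},\tau^{-5})\,\Omega_\cV(X_1,Y)^{1/2}\,\Omega_\cV(X_2,Y)^{1/2}.
\end{equation}
Since $LY\ll\tau\min(X_1,X_2)$, this is
\[
\ll MW(B)A^{1-1/n}(X_1X_2)^{1/n}\min(\tau^{1/(2n)},\tau^{-1+1/n}).
\]
The dyadic sums are geometric.
\end{proof}

The proof shows that we may truncate to $X_i\geq\delta B_i$ and $\delta\leq\tau\leq1/\delta$, with a relative error tending to $0$ with $\delta$. With $L=1$ the lemma also covers $A\asymp B$, since rescaling $A$ by a constant only changes $\Psi$.

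\section{The contribution of $n$-th powers}

For $\nu\in\cP$, let $\fr(\nu)$ be the ideal of the non-core labels of $\nu$. By (C1) it is $n$-full, meaning that each of its prime factors has exponent at least $n$.

\begin{lemma}[Reduction to cores]\label{lem:remove}
Let $X\geq Y\geq1$. Suppose that $\Omega(A,B)\ll A+M'A^{1-1/n}B^{2/n}$ whenever $1\leq B\leq Y$ and $A/B\geq X/Y$. Then
\[
\Omega_\cV(X,Y)\ll\sum_\fr\Big(X+\frac{M'X^{1-1/n}Y^{2/n}}{N(\fr\rad\fr)^{1/n}}\Big),
\]
where $\fr$ runs over the values of $\fr(\nu)$ for $\nu\in\cV$ with $N\nu\leq Y$.
\end{lemma}

\begin{proof}
Fix the non-core part $\kappa$ of $\nu$, with ideal $\fr$. By (C3), only rows with labels $\hat\kappa$ at the primes dividing $\fr$ contribute. Put $\theta=|T(\hat\kappa,\kappa)|^2$, so that $\theta\leq N\hat\kappa$ and $\theta\leq N(\fr/\rad\fr)$. This block has squared norm at most
\[
\theta\,\Omega(X/\theta,Y/N\fr)\ll X+M'\theta^{1/n}X^{1-1/n}(Y/N\fr)^{2/n}.
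\]
Distinct $\kappa$ with the same ideal have distinct $\hat\kappa$, so their blocks occupy disjoint rows and columns. The same bound therefore holds for all columns with $\fr(\nu)=\fr$ together. Now sum over $\fr$.
\end{proof}

The series $\sum N(\fr\rad\fr)^{-1/n}$ over $n$-full ideals converges. To count them, write $\fr=\fr_0\fe^n$ with $\fr_0$ $n$-th power free, so that $\rad\fr_0\mid\fe$. For $P\geq1$ we get
\begin{equation}\label{eq:count}
\#\{\fr:N\fr\leq Y,\ N\fe^n\leq Y/P\}\ll\sum_{\fr_0}\frac{Y^{1/n}}{\max(P,N\fr_0)^{1/n}N(\rad\fr_0)}\ll\frac{Y^{1/n}}{P^{1/(2n)}}.
\end{equation}

Next we evaluate the terms that are nearly $n$-th powers. Let $\cV(\fh_0)$ be the set of $\nu$ whose ideal has $n$-th power free part $\fh_0$. In the next lemma, mean squares are taken over $\mu,\mu'\in\cC$ with $N\mu\leq B_1$ and $N\mu'\leq B_2$, uniformly in $B_1,B_2$.

\begin{lemma}[The polar term]\label{lem:polar}
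For fixed $Q$ and $\fh_0$,
\[
\sum_{\nu\in\cV(\fh_0)}\overline{T_Q(\mu,\nu)}T_Q(\mu',\nu)N\nu^{-w}=\zeta^S(nw)\,\eta(\mu)\overline{\eta(\mu')}\,J(w;\mu,\mu'),
\]
where $J$ is holomorphic and bounded in mean square for $\Re w\geq3/(4n)$. Moreover $J(1/n;\mu,\mu')$ is a mean square limit of finite sums of products $\phi(\mu)\phi'(\mu')$ of local functions. The same holds for $|T_Q|$, without the factors $\eta$.
\end{lemma}

\begin{proof}
Up to local functions and the factors $1-q^{-nw}$ for $q\leq Q$, we have $J=\prod_{q>Q}h_\fp$, where
\[
h_\fp=(1-q^{-nw})\sum_{|\nu_\fp|\equiv\ord_\fp\fh_0\ (n)}\overline{T_\fp(\mu_\fp,\nu_\fp)}T_\fp(\mu'_\fp,\nu_\fp)q^{-|\nu_\fp|w}.
\]
Let $j,j'$ be the sizes of $\mu_\fp,\mu'_\fp$. There is at most one term with $|\nu_\fp|=i$, and by \eqref{eq:e} it has absolute value at most
\[
q^{(j+j')/2-3\max(i,j,j')/(4n)}.
\]
Hence $\sum_{\mu_\fp,\mu'_\fp}q^{-j-j'}|h_\fp|^2$ converges. Suppose $\fp\nmid\fh_0$. Then $h_\fp=1$ if $j+j'=0$, and $h_\fp=1-q^{-nw}$ if $j+j'=1$. In general the term $i=0$ is at most $1$ in absolute value, and all others have $i\geq n$. Therefore
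\[
\sum_{\mu_\fp,\mu'_\fp}q^{-j-j'}\big(|h_\fp-1|+|h_\fp-1|^2\big)\ll q^{-3/2}.
\]
There are $O(B_1B_2\prod q^{-j-j'})$ pairs with prescribed labels at any finite set of primes. Expanding the right side of $|\prod h_\fp-1|^2\leq\prod(1+|h_\fp-1|)^2-1$, we find that $\prod_{q>P}h_\fp-1$ has mean square $O(P^{-1/2})$ for large $P$. The same expansion bounds $J$ in mean square. It also lets us approximate $J$ by truncating first the product and then the sizes of the labels.
\end{proof}

In \eqref{eq:D}, the character $\psi'$ is constant on $\cV(\fh_0)$. Move the contour to $\Re w=3/(4n)$, and bound the new integral in Hilbert--Schmidt norm. On the block $N\mu\leq B_1$, $N\mu'\leq B_2$, this gives
\begin{equation}\label{eq:residue}
\sD[\cV(\fh_0)]=(\text{the residue at }w=1/n)+O\big(A(B_1B_2/A)^{3/(4n)}\big).
\end{equation}
The residue is a constant times $A^{1-1/n}N(\fb\fb')^{1/n-1/2}\eta(\mu)\overline{\eta(\mu')}J(1/n;\mu,\mu')$.

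\section{The recursion}

Given $P\geq1$, put
\[
\cV_0=\bigcup_{N\fh_0\leq P}\cV(\fh_0),\qquad\cV_1=\{\nu:N\fr(\nu)\leq P\},\qquad\cV_2=\cP\setminus(\cV_0\cup\cV_1).
\]
We write $\eps_P$ for a quantity tending to $0$ as $P\to\infty$.

\begin{prop}[Upper bounds]\label{prop:upper}
For $X,Y,L\geq1$,
\begin{gather}
\Omega_\cP(X,Y)\ll\max(X,Y)Y^{1/n},\qquad\Omega^\cP(X,Y)\ll X+X^{1-1/n}Y^{2/n}+X^{1/n}Y,\label{eq:complete}\\
\Omega(X,Y)\ll\Delta(X,Y)\ll\max(X,Y)\min(X,Y)^{1/n},\label{eq:core}\\
\Omega_{\cV_2}(X,Y)\ll\eps_P\max(X,Y)Y^{1/n},\label{eq:V2}\\
\Omega_{\cP\setminus\cV_0}(X,Y)\ll(\eps_P+L^{-1/n})\max(X,LY)Y^{1/n}.\label{eq:V0}
\end{gather}
\end{prop}

\begin{proof}
Let $Z<\infty$, and let $M$ be the least constant admissible in Lemma \ref{lem:dual} for $\cV=\cP$. It is finite, because the Hilbert--Schmidt norm gives $\Omega_\cP(X,Y)\ll XY^3$. Apply Proposition \ref{prop:Poisson} with $Q=1$, $\psi=1$ and $F\geq\mathbf 1_{[0,1]}$. By Lemma \ref{lem:dual},
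\begin{equation}\label{eq:step}
\Omega(A,B)\leq\Omega^\cP(A,B)\ll A+MW(B)A^{1-1/n}B^{2/n}\qquad(A\geq LB).
\end{equation}
For $X\geq LY$, Lemma \ref{lem:remove} and \eqref{eq:count} now give
\[
\Omega_\cP(X,Y)\ll XY^{1/n}+MW(Y)X^{1-1/n}Y^{2/n}\leq(1+L^{-1/n}M)XY^{1/n}W(Y).
\]
Since $\Omega_\cP$ increases with $X$, we obtain $M\leq C(1+L^{-1/n}M)$, with $C$ independent of $L$ and $Z$. Fix $L$ so large that this forces $M\leq2C$, and let $Z\to\infty$. This proves the first bound.

We may then use \eqref{eq:step} with $L=1$, $W=1$ and $M\ll1$. Together with Remark \ref{rem:dual}, this gives the rest of \eqref{eq:complete} and \eqref{eq:core}.

If $\nu\notin\cV_0$ and $N\nu\leq Y$, then $\fr(\nu)$ is counted in \eqref{eq:count}. If $\nu\in\cV_2$, then also $N\fr(\nu)>P$. So Lemma \ref{lem:remove} gives \eqref{eq:V2} and \eqref{eq:V0}, after increasing $X$ to $\max(X,Y)$ or $\max(X,LY)$ respectively.
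\end{proof}

\section{Removal of large squarefull parts}\label{sec:sqfull}

The next result will take us from $T$ back to the original matrix.

\begin{prop}[Squarefull parts]\label{prop:tight}
Restrict $T$ to rows and columns in $\cC$ of norm at most $X$. Keep only the rows, or only the columns, whose ideal has squarefull part of norm greater than $P$. The resulting matrix has squared norm at most $(\eps_P+o(1))X^{1+1/n}$ as $X\to\infty$.
\end{prop}

\begin{proof}
By \eqref{eq:core}, a block with prescribed labels $\kappa,\kappa'$ has squared norm
\begin{equation}\label{eq:block}
\ll\frac{|T(\kappa,\kappa')|^2}{\min(N\kappa,N\kappa')}\cdot\frac{X^{1+1/n}}{(N\kappa\,N\kappa')^{1/(2n)}}.
\end{equation}
The first fraction is at most $1$. Summing square roots, we see that large labels at any fixed prime are negligible.

Call a partition \emph{wide} if it has a part of size at least $2$, and \emph{tall} if it has at least two parts. Let $\cB_Q$ be either the set of families with a wide label at some $q>Q$, or the corresponding set for tall labels. It suffices to show that the rows and the columns in $\cB_Q$ are negligible as $Q\to\infty$.

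\emph{Wide columns.} Let $T[\fd]$ consist of the columns whose wide primes have product $\fd$. Suppose $N\fd,N\fd'\in(D,2D]$, and write $\fd=\fg\fd_1$ and $\fd'=\fg\fd_2$ with $\fg=(\fd,\fd')$. Consider a nonzero term $T(\lambda,\mu)\overline{T(\lambda,\mu')}$ of $T[\fd']^*T[\fd]$.

If $\fp\mid\fd_1$, then $\max\cM(\mu_\fp)\geq1>\max\cM(\mu'_\fp)$. So $y=\max\cM(\mu_\fp)$ in \eqref{eq:adj}, and
\[
e(\lambda_\fp,\mu_\fp)\leq|\mu_\fp|-1,\qquad e(\lambda_\fp,\mu'_\fp)\leq|\lambda_\fp|-1.
\]
For $\fp\mid\fd_2$ the roles of $\mu$ and $\mu'$ are exchanged. Now prescribe the labels at the primes dividing $\fd\fd'$. The only blocks of $T[\fd]$ that contribute satisfy
\[
|T(\kappa,\kappa')|^2\leq\min\Big(\frac{N\kappa}{N\fd_2},\frac{N\kappa'}{N\fd_1}\Big)\ll\frac{N\fg}D\min(N\kappa,N\kappa'),
\]
and similarly for $T[\fd']$. The ideal of $\kappa'$ is divisible by $\fd^2$, so $\sum_{\kappa,\kappa'}(N\kappa\,N\kappa')^{-1/(4n)}\ll D^{-1/(2n)+\eps}$. Thus \eqref{eq:block} gives
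\[
\|T[\fd']^*T[\fd]\|\ll N\fg\,D^{-1-1/n+\eps}X^{1+1/n}.
\]
By Schur's test, the columns with $N\fd\in(D,2D]$ have squared norm $O(D^{-1/n+\eps}X^{1+1/n})$. Summing over dyadic $D\geq Q$ settles wide columns. Tall rows follow by Remark \ref{rem:dual}.

\emph{The other two cases.} We show that if the rows in $\cB_Q$ are negligible, then so are the columns. The converse follows by Remark \ref{rem:dual}. Apply Poisson summation and \eqref{eq:piece}, with $\mu,\mu'\in\cB_Q$. After truncating the dyadic sums, it is enough to show that the rows in $\cB_Q$ remain negligible when the columns run over all of $\cP$.

The columns in $\cV_2$ contribute $\eps_PX^{1+1/n}$, by \eqref{eq:V2}. Fix $P$ and let $Q>P$. The columns in $\cV_1$ form boundedly many blocks, each a multiple of a submatrix with rows in $\cB_Q$ and columns in $\cC$. These are negligible by hypothesis.

For each $\cV(\fh_0)\subset\cV_0$, replace $T$ by $|T|$, insert a weight $F(N\nu/X)$, and apply Lemma \ref{lem:polar}. The Gram matrix of the rows is a constant times $X^{1/n}J(1/n;\mu,\mu')$, up to $O(X^{1+3/(4n)})$ in norm. The set $\cB_Q$ has density $O(1/Q)$, and $J(1/n)$ is a mean square limit of bounded functions. So the Hilbert--Schmidt norm on $\cB_Q\times\cB_Q$ is at most $(\eps_Q+o(1))X^{1+1/n}$.
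\end{proof}

\section{The balanced range}\label{sec:balanced}

In this section $T$ has rows and columns in $\cC$, unless we say otherwise.

\subsection{A commutation relation}

A \emph{profile} $a$ is a family of operators $a_X=\sum_iE_if_i(N/X)$, where the sum is finite, the $E_i$ are fixed local operators, and $f_i\in C_c^\infty(0,\infty)$. Products, adjoints and dilates $X\mapsto a_{cX}$ of profiles are profiles.

Put $v_X(\mu)=X^{-1/2}\overline{\eta(\mu)}$. Changing a label multiplies $\eta$ by a local function. Hence, for all profiles $a,b$,
\begin{equation}\label{eq:mean}
\lim_{X\to\infty}\langle a_Xv_X,b_Xv_X\rangle\quad\text{exists}.
\end{equation}

\begin{lemma}\label{lem:kill}
For all profiles $a,b$ we have $\|b_XT^*a_Xv_X\|^2=o(X^{1+1/n})$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:tight} and the block structure, it suffices to show that
\[
\sum_{\fb\text{ squarefree}}\psi(\fb)\overline{\chi_\fb(\fh)}f(N\fb/X)
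\]
has $\ell^2$-norm $o(X^{1+1/(2n)})$ over squarefree $\fh$ with $N\fh\asymp X$. Here $\fb,\fh$ have no prime factor with $q\leq Q$, and $Q,\psi,f$ are fixed. Detect squarefreeness by M\"obius inversion, writing $\fb=\fe^2\fb_1$. For fixed $\fe$, the smooth sum over $\fb_1$ is $O(X^{1/2+\eps})$ by the functional equation, so its $\ell^2$-norm is $O(X^{1+\eps})$. By \eqref{eq:complete}, that norm is also $O(X^{1+1/(2n)}N\fe^{-1-1/n})$ uniformly in $\fe$. Dominated convergence finishes the proof.
\end{proof}

\begin{prop}[Commutation relation]\label{prop:comm}
Fix profiles $a,b,b'$, a number $\eps>0$, and a compact set $I\subset(0,\infty)$. There are finitely many profiles $u^i,\tilde u^i,p^i,r^i,\tilde p^i$ with the following property. If $A/B\in I$, $H=B^2/A$, and $B$ is large, then
\[
b_BT^*a_ATb'_B=A^{1-1/n}B^{2/n}\sum_i\langle\,\cdot\,,\tilde u^i_Bv_B\rangle\,u^i_Bv_B+\frac AB\sum_ip^i_BTr^i_HT^*\tilde p^i_B,
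\]
up to an operator of norm at most $\eps B^{1+1/n}$.
\end{prop}

\begin{proof}
Take $Q$ large, so that the given profiles involve only primes with $q\leq Q$. By \eqref{eq:block}, we may restrict all labels at these primes to a finite set.

Next allow the inner index $\lambda$ to have non-core labels at $q>Q$. The new rows are bounded by Lemma \ref{lem:remove} for $T^*$, with $\fr\neq(1)$ composed of primes $q>Q$. The convergent series in that lemma contributes $\eps_QB^{1+1/n}$. Ideals free of primes $q\leq Q$ have density $\eps_Q$, so the argument for \eqref{eq:count} shows that the number of such $\fr$ is at most $(\eps_Q+o(1))A^{1/n}$. The new rows therefore make an acceptable error, and we now fix $Q$.

By the block structure, we are left with finitely many operators $T_Q^*\psi F(N/A)T_Q$, multiplied on both sides by profiles. Apply Proposition \ref{prop:Poisson}. The diagonal term is $O(A)$, which is negligible. Write each dual operator as
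\[
\sD=\sD[\cV_0]+\sD[\cV_1]+\sD[\cV_2]-\sD[\cV_0\cap\cV_1].
\]
The third term is acceptable for large $P$, by \eqref{eq:V2} and Lemma \ref{lem:dual}. Fix such a $P$. By \eqref{eq:residue} and Lemma \ref{lem:polar}, the first term is approximated by the first sum in the statement.

In the other two terms, we may restrict $N\nu/H$ smoothly to a compact subset of $(0,\infty)$. There are finitely many non-core parts, and each gives a block of $T$ up to local operators. If $\nu\in\cV_0\cap\cV_1$, the squarefull part of the ideal of its core labels has norm $\gg H$. So the fourth term is negligible by Proposition \ref{prop:tight}.

In $\sD[\cV_1]$, the integral over $w$ is $A/B$ times a fixed smooth function of $N\mu/B$, $N\nu/H$ and $N\mu'/B$. All three variables lie in compact sets. Expand this function, with smooth cutoffs, in an absolutely convergent Fourier series. Truncating the series gives the second sum.
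\end{proof}

\subsection{The limiting space}

Take any sequence $X\to\infty$ and a free ultrafilter on its indices. Bounded sequences in $\ell^2(\cC)$, with the ultralimit of the inner products and modulo null vectors, form a Hilbert space. A bounded sequence of operators acts on this ultraproduct, with norm equal to the ultralimit of the norms.

Profiles act in this way. So do the \emph{raising operators} $X^{-(1+1/n)/2}a_XTb_X$, by \eqref{eq:core}, and their adjoints, the \emph{lowering operators}. Let $\cH_1$ be the closed span of the vectors $(a_Xv_X)$. Let $\cH_{k+1}$ be the closed span of the images of $\cH_k$ under raising operators. These spaces are stable under profiles, and do not change if $X$ is multiplied by a constant.

\begin{lemma}[Orthogonality]\label{lem:orth}
Lowering operators annihilate $\cH_1$ and map $\cH_{k+1}$ into $\cH_k$. The spaces $\cH_k$ are mutually orthogonal.
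\end{lemma}

\begin{proof}
The first claim is Lemma \ref{lem:kill}. It implies $\cH_1\perp\cH_k$ for $k\geq2$. Apply Proposition \ref{prop:comm} to a vector in $\cH_k$. If $k=1$, the first sum lies in $\cH_1$ and the second vanishes. If $k\geq2$, the first vanishes and the second lies in $\cH_k$ by induction. This proves the second claim. Orthogonality follows by taking adjoints and using induction again.
\end{proof}

Let $\cH'$ be the orthogonal complement of $\bigoplus_k\cH_k$. It is stable under profiles and under raising and lowering operators.

\begin{lemma}[No further contribution]\label{lem:complete}
Raising operators vanish on $\cH'$.
\end{lemma}

\begin{proof}
Let $\Omega'(x,y)$ be the supremum of the squared norms on $\cH'$ of
\[
X^{-(1+1/n)/2}f(N/X)\,T\,g(N/X),
\]
over $f\in C_c^\infty(0,x)$ and $g\in C_c^\infty(0,y)$ bounded by $1$. Let $M'$ be least such that $\Omega'(x,y)\leq M'x^{1-1/n}y^{2/n}$ whenever $x\geq Ly$. It is finite by \eqref{eq:core}.

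Repeat the proof of \eqref{eq:step} for a vector in $\cH'$, splitting $\sD$ as in Proposition \ref{prop:comm}. In the limit, the diagonal and $\sD[\cV_0\cap\cV_1]$ vanish. So does the contribution of $\sD[\cV_0]$, whose range lies in $\cH_1$. The contribution of $\sD[\cV_2]$ tends to $0$ as $P\to\infty$.

For $\sD[\cV_1]$ we use the proofs of Lemmas \ref{lem:dual} and \ref{lem:remove}. They modify the given vector only by local operators and smooth functions of the norm, so they stay inside $\cH'$. Lemma \ref{lem:remove} now has no term $X$, and bounds the analogue of $\Omega_{\cV_1}$ by a constant times
\[
M'\max(x,Ly)^{1-1/n}y^{2/n}\leq M'L^{-1/n}\max(x,Ly)y^{1/n}.
\]
The constant is independent of $P$ and $L$. Lemma \ref{lem:dual} then gives $M'\ll L^{-1/n}M'$, so $M'=0$ for large $L$. Since $\Omega'$ increases with $x$, it vanishes identically.
\end{proof}

Fix $\Lambda>0$. Put $X_k=\Lambda^kX$ and
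\[
\Delta_k:=X_{k+1}^{1-k/n}X_k^{(k+1)/n}=\Lambda^{k+1}X^{1+1/n}.
\]
To a word $(a^k,\dots,a^1)$ of profiles we attach a vector, by
\[
z(a^1)=a^1_{X_1}v_{X_1},\qquad z(a^{k+1},\dots,a^1)=\Delta_k^{-1/2}a^{k+1}_{X_{k+1}}T\,z(a^k,\dots,a^1).
\]
For each $\Lambda$, the words of length $k$ span a dense subspace of $\cH_k$.

\begin{lemma}[Uniqueness of the limit]\label{lem:unique}
The inner product of the vectors attached to two words of length $k$ does not depend on $\Lambda$, on the sequence $X$, or on the ultrafilter.
\end{lemma}

\begin{proof}
Restrict $\Lambda$ to a compact set. Let $z$ be attached to a word of length $k+1$, and let $b$ be a profile. We claim that $\Delta_k^{-1/2}b_{X_k}T^*z$ is approximated, to any accuracy, by a linear combination of words of length $k$ that is independent of the three choices.

The vector in question has the form $\Delta_k^{-1}b_{X_k}T^*a_{X_{k+1}}Tz'$, with $z'$ attached to a word of length $k$. Apply Proposition \ref{prop:comm} with $(A,B,H)=(X_{k+1},X_k,X_{k-1})$, taking for $b'$ a cutoff equal to $1$ on the support of $z'$. If $k=1$, only the first sum survives. Its prefactor is $\Delta_1$, and the claim follows from \eqref{eq:mean}. If $k\geq2$, only the second sum survives. Since $\Lambda/\Delta_k=1/\Delta_{k-1}$, it equals
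\[
\sum_i\Delta_{k-1}^{-1/2}p^i_{X_k}T\Big(\Delta_{k-1}^{-1/2}r^i_{X_{k-1}}T^*\tilde p^i_{X_k}z'\Big),
\]
and the claim follows by induction.

Moving one factor $T$ across an inner product now reduces words of length $k+1$ to words of length $k$. For length $1$ the lemma is \eqref{eq:mean}.
\end{proof}

\begin{prop}[Balanced range]\label{prop:balanced}
There are $c_1,\dots,c_{n-2}\geq0$ such that, as $B\to\infty$ and $A/B\to\Lambda\in(0,\infty)$,
\[
B^{-1-1/n}\cL(A,B)\to\max_{1\leq k\leq n-2}c_k\Lambda^{1-k/n}.
\]
If $c_{n-2}>0$, then every $c_k$ is positive.
\end{prop}

\begin{proof}
By monotonicity we may assume $A=\Lambda B$. Let $T^\circ$ be the part of $T$ that corresponds to $(\chi_\fa(\fb))$ on $m$-th power free ideals. Let $f,g\in C_c^\infty(0,1)$ be bounded by $1$, and consider $f(N/A)T^\circ g(N/B)$.

Imposing the conditions that define $T^\circ$ only at $q\leq Q$ gives, after normalization, a raising operator. By Proposition \ref{prop:tight}, these converge in norm to our operator as $Q\to\infty$. So it annihilates $\cH'$ and maps $\cH_k$ into $\cH_{k+1}$. Its norm is therefore the supremum of its norms on the $\cH_k$.

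Apply Lemma \ref{lem:unique} with $X_k=B$. It shows that the squared norm on $\cH_k$, normalized by $\Delta_k=A^{1-k/n}B^{(k+1)/n}$, is a number $c_k(f,g)$ independent of all choices. Put $c_k=\sup_{f,g}c_k(f,g)$. Then every ultralimit of $B^{-1-1/n}\cL(A,B)$ is at least $\sup_kc_k\Lambda^{1-k/n}$.

For the reverse inequality, multiply $A$ and $B$ by $1+\delta$, and take $f=g=1$ on $[\delta,(1+\delta)^{-1}]$. The omitted small ideals are negligible as $\delta\to0$, by \eqref{eq:core}. So all ultralimits agree, and the limit exists. Also \eqref{eq:core} gives $c_k\Lambda^{1-k/n}\ll\Lambda^{2/n}$ for $\Lambda\leq1$. Letting $\Lambda\to0$ shows that $c_k=0$ for $k\geq n-1$.

Suppose $c_{n-2}>0$. Then $\cH_{n-1}\neq0$, so for each $k\leq n-2$ some raising operator is nonzero on $\cH_k$. By Proposition \ref{prop:tight}, for large $Q$ the same holds for one of its blocks with prescribed labels at $q\leq Q$ and labels of size at most $1$ elsewhere. Up to local operators, which preserve $\cH_k$, this block is a multiple of a submatrix of $T^\circ$. Hence $c_k>0$.
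\end{proof}

\section{The unbalanced range}\label{sec:unbalanced}

Now let $A/B\to\infty$. The columns are the $m$-th power free ideals with $N\fb\leq B$, with labels $(1^j)$. Fix $F\geq0$ as in Proposition \ref{prop:Poisson}. Let $G_Q=T^*F(N/A)T$, where the rows run over those $\lambda\in\cP$ with labels $(i)$, $0\leq i<m$, at every $q\leq Q$. Let $G$ be obtained by imposing this at all primes. Then $0\leq G\leq G_Q\leq G_1$, and $\|G\|$ is a smoothed version of $\cL(A,B)$.

The restriction at $q\leq Q$ changes the local series $U$ only when $j=j'$. It makes $(1-t)U(t)$ equal to $1-t^m$ for $j=0$, and to $1-t$ for $j\geq1$. Define the corresponding $D$ by \eqref{eq:diag}:
\begin{equation}\label{eq:newD}
D(u)=\frac{1-(qu)^{-m}}{1-u}\quad(j=0),\qquad D(u)=q^ju^{2j}\,\frac{1-(qu)^{-1}}{1-u}\quad(j\geq1).
\end{equation}
The proof of Proposition \ref{prop:Poisson}, with no prime omitted and no twist, applies to $G_Q$ with these factors. Its diagonal term is $\rho\widehat F(1)A\,d_Q$, where $d_Q$ is a local function and
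\[
0\leq d_Q\leq\prod_{q\leq Q}(1-q^{-m}).
\]
Once labels and $Q$-classes are fixed, the factors $D$ at $q\leq Q$ can be absorbed into $\Psi$. So the remaining term is a finite sum of dual operators, up to local operators.

When $B\to\infty$, we form the ultraproduct of the column spaces. Let $\cF$ be the closed span of the vectors $B^{-1/2}\bar\eta f(N/B)\phi$, with $f\in C_c^\infty(0,1)$ and $\phi$ local. By \S\ref{sec:char}, it is the $L^2$-space of the independent variables
\begin{equation}\label{eq:variables}
x=N\fb/B,\qquad[\fb],\qquad j_\fp=\ord_\fp\fb,\qquad\{\fp,\fb\}.
\end{equation}
The measure is $\rho\,dx$ for $x$, and gives mass $(1-q^{-1})q^{-j}$ to $j_\fp=j<m$. For the other variables it is the uniform probability measure.

\begin{lemma}[The extra rows]\label{lem:extra}
If $B\ll A^{1/2}$ and $|z_\fb|\ll B^{-1/2}$, then
\[
\langle(G_Q-G)z,z\rangle\ll A\big(Q^{-1/3}+1/\log A\big).
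\]
\end{lemma}

\begin{proof}
A nonzero extra row has, at some $q>Q$, a label $(x,1^j)$ of size $i\geq2$. This label meets only the columns with $j_\fp=j$. Its weight is $q^{j/2}$, and that part of $z$ has squared norm $O(q^{-j})$. By \eqref{eq:complete}, summed over $i$ and $j$, the total is
\[
\ll\sum_{Q<q\ll A^{1/2}}\Big(\frac A{q^2}+\Big(\frac A{q^2}\Big)^{1-1/n}B^{2/n}+\Big(\frac A{q^2}\Big)^{1/n}B\Big).
\]
Now use $n\geq3$ and Chebyshev's bound for prime ideals.
\end{proof}

\subsection{The range $B^2\ll A$}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
The column $\fb=(1)$ shows that $\|G\|\geq(\rho\widehat F(1)/\zeta^S(m)+o(1))A$. If $H=0$, the dual operators are $o(A)$ by Lemma \ref{lem:dual}. The result follows on letting $Q\to\infty$ and $F\to\mathbf 1_{[0,1]}$.

Let $H>0$, and let $\bG_Q,\bG$ be the ultralimits of $G_Q/A$ and $G/A$. By \eqref{eq:piece}, we may truncate the dual operators to bounded $N\nu$ with an arbitrarily small error. For fixed $\nu$, the function $\eta\,T(\cdot,\nu)$ is a mean square limit of local functions. Hence $\bG_Q-\rho\widehat F(1)d_Q$ vanishes on $\cF^\perp$, and acts on $\cF$ by an operator that depends only on $H,F,Q$.

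By Lemma \ref{lem:extra} and $0\leq\bG_Q-\bG\leq\bG_1$, we have $\bG_Qz\to\bG z$ for $z\in\cF$. So $\bG$ preserves $\cF$, and its restriction depends only on $H$ and $F$. On $\cF^\perp$, the inequalities $\bG\leq\bG_Q$ bound it by $\rho\widehat F(1)/\zeta^S(m)$. Thus every ultralimit of $\|G\|/A$ equals
\[
\Phi_F(H):=\max\big(\rho\widehat F(1)/\zeta^S(m),\ \|\bG|_\cF\|\big).
\]

Put $\Phi=\sup_{F\leq\mathbf 1_{[0,1]}}\Phi_F$, a nondecreasing function. Then $\liminf\cL/A\geq\Phi(H)$. Replacing $A$ by $(1+\delta)A$ gives $\limsup\cL/A\leq(1+\delta)\Phi(H)$. So the limit is $\Phi(H)$. Since this holds for every sequence with $B^2/A\to H$, a diagonal argument shows that $\Phi$ is continuous. The transposed symbol gives $\Phi^*$.
\end{proof}

\subsection{The range $A=o(B^2)$}

\begin{prop}\label{prop:middle}
Let $c$ be the expression in Theorem \ref{thm:constant}. Then $c>0$, and $\cL(A,B)\sim cA^{1-1/n}B^{2/n}$ as $A/B\to\infty$ and $B^2/A\to\infty$.
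\end{prop}

\begin{proof}
Let $\bG_Q,\bG$ be the ultralimits of $G_Q,G$ divided by $A^{1-1/n}B^{2/n}$. Consider a block of $G_Q$ with lengths $B_1,B_2\leq B$ and $B_1B_2\geq A$. By Lemma \ref{lem:dual}, \eqref{eq:V0} and \eqref{eq:residue}, it equals the sum of the residues with $N\fh_0\leq P$, up to an error of norm
\begin{equation}\label{eq:error}
\ll_QA^{1-1/n}(B_1B_2)^{1/n}\Big(\eps_P+O_P\big((B_1B_2/A)^{-1/(4n)}\big)+o(1)\Big).
\end{equation}
In particular, $\bG_Q$ vanishes on $\cF^\perp$.

\emph{Removing the extra rows.} We compare two column lengths; a similar device appears in \cite{XS}. Fix $f$ and $\phi$, and put $z^Y=Y^{-1/2-1/n}\bar\eta f(N/Y)\phi$. Let $B'=LA^{1/2}$, with $L$ a large constant. For $B_1,B_2\in\{B,B'\}$, the residues contribute asymptotically the same multiple of $A^{1-1/n}$ to $\langle G_1z^{B_1},z^{B_2}\rangle$. So \eqref{eq:error} gives
\[
\langle G_1(z^B-z^{B'}),z^B-z^{B'}\rangle\leq(\eps_L+o(1))A^{1-1/n}.
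\]
Lemma \ref{lem:extra} gives $\langle(G_Q-G)z^{B'},z^{B'}\rangle\ll_L(Q^{-1/3}+o(1))A^{1-1/n}$. Let $Q\to\infty$ and then $L\to\infty$. Since $0\leq G_Q-G\leq G_1$, we conclude that $\bG_Qz\to\bG z$ for all $z\in\cF$.

\emph{The limiting operator.} Put $u=q^{-1/n}$. For $0\leq h<n$, let $D^{[h]}_{jj'}$ be the part of the local series $D$, for the labels $(1^j),(1^{j'})$, whose exponents are congruent to $h$ modulo $n$. Define
\[
E_{\fp,h}=\big(q^{-(j+j')/2}D^{[h]}_{jj'}(u)\big)_{0\leq j,j'<m}.
\]
The residue of $\zeta^S(nw)$ is $\rho/n$. So in the variables \eqref{eq:variables}, the kernel of $\bG_Q$ is
\[
\frac\rho n\widehat F\big(1-\tfrac1n\big)(xx')^{1/n-1/2}\,\sS_{[\fb],[\fb']}\sum_{(h_\fp)}\prod_\fp(1-q^{-1})\{\fp,\fb'/\fb\}^{h_\fp}D^{[h_\fp]}_{j_\fp j'_\fp}(u),
\]
where almost all $h_\fp$ are zero. Distinct sequences $(h_\fp)$ act on orthogonal subspaces, and each term is a tensor product. As $\int_0^1x^{2/n-1}dx=n/2$, we obtain
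\begin{equation}\label{eq:normGQ}
\|\bG_Q\|\leq\frac{\rho^2}2\widehat F\big(1-\tfrac1n\big)\frac{\|\sS\|}{|R|}\prod_\fp(1-q^{-1})^2\max_h\|E_{\fp,h}\|.
\end{equation}

\emph{The local norms.} Let $j<j'$ and $s=j+j'-1$. By \eqref{eq:off}, the entry $E_{\fp,h}(j,j')$ vanishes unless $s\equiv h\pmod n$, and then it has absolute value $q^{-1/2}u^s$. From the definition, $E_{\fp,0}(0,1)=E_{\fp,0}(1,0)=q^{-1/2}$. Since $m\leq n$, each $E_{\fp,h}$ splits into blocks of size at most two.

Suppose $q\leq Q$. By \eqref{eq:newD}, we have $0\leq E_{\fp,h}(0,0)\leq u^ha_q$, with equality for $h=0$. For $j\geq1$, the entry $E_{\fp,h}(j,j)$ equals $u^i$ if some $i\in[2j,2j+n-2]$ is congruent to $h$, and is zero otherwise. In a block $\{j,j'\}$, these exponents are $s$ for $j$ and $s+n$ for $j'$. So the block is bounded entrywise by $u^s$ times the matrix \eqref{eq:two}, and equals that matrix for $\{j,j'\}=\{0,1\}$. Blocks of size one are at most $a_q$. Hence $\max_h\|E_{\fp,h}\|=\beta(q)$, attained at $h=0$.

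Suppose $q>Q$. The coefficients of $D_{jj}$ lie in $[0,q^j]$, its constant term is at most $1$, and $D_{00}=(1-u)^{-1}$. Thus $\|E_{\fp,h}\|\ll q^{-1/n}$ for $h\neq0$. Also $E_{\fp,0}(0,0)=(1-q^{-1})^{-1}$, and $E_{\fp,0}(j,j)\ll q^{-1}$ for $j\geq1$.

In both cases $\max_h\|E_{\fp,h}\|=1+2q^{-1}+O(q^{-2})$. The Rayleigh quotient of $E_{\fp,0}$ at the vector $(q^{-j/2})_j$, which represents the constant function, has the same expansion. So the product defining $c$ converges. Also $c>0$, because local gamma factors do not vanish in $0<\Re s<1$.

Letting $Q\to\infty$ in \eqref{eq:normGQ} gives $\|\bG\|\leq(1-\frac1n)\widehat F(1-\frac1n)c$. For the reverse inequality, test $\bG_Q$ on product vectors. Take extremal vectors in $x$, in $[\fb]$, and in $j_\fp$ for $q\leq Q_0$, and constant functions in all other variables. Let $Q\to\infty$, using $\bG_Qz\to\bG z$, and then let $Q_0\to\infty$. This gives equality. Finally, approximate $\mathbf 1_{[0,1]}$ by $F$ from above and below, so that $\widehat F(1-\frac1n)\to n/(n-1)$.
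\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{thm:main}(1) and \ref{thm:constant}]
Let $A/B\to\infty$ slowly enough that the formula of Proposition \ref{prop:balanced} still holds. Comparing with Proposition \ref{prop:middle} gives $c_1=c$. The same argument for the transposed symbol, with $A/B\to0$, evaluates $c_{n-2}$ and shows that it is positive. Hence all the $c_k$ are positive.

Any sequence with $\min(A^2/B,B^2/A)\to\infty$ has a subsequence along which $A/B$ tends to $\infty$, to $0$, or to a positive number. The asymptotic formula holds along it, by Proposition \ref{prop:middle}, its transpose, or Proposition \ref{prop:balanced} respectively. So it holds along the whole sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cubic}]
Here $S=\{v\}$ with $v=(\sqrt{-3})$, and we have $|R|=9$, $\alpha=1$ and $\rho=2\pi/(9\sqrt3)$. Also $\beta(q)=\frac14(1+\sqrt{1+4/q})^2$. Choose the additive character to have trivial conductor at $v$ as well. The archimedean gamma factor at $s=2/3$ is then $(2\pi/\sqrt3)^{1/3}\Gamma(1/3)/\Gamma(2/3)$.

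By cubic reciprocity and its supplements, the $v$-components of the $\omega_\fb$ are the nine cubic characters of $K_v^\times$ that are trivial on $1+3\mathcal O_v$. Write them as $\theta\xi^i$ with $i\in\{0,\pm1\}$, where $\theta$ is unramified and $\xi$ has conductor $(3)$. Put $z=\theta(\sqrt{-3})$ and $u=3^{-1/3}$.

At $s=2/3$ the gamma factor at $v$ is $(1-zu^2)/(1-\bar zu)=1+\bar zu$ if $i=0$. If $i=\pm1$, it is $\epsilon^i\bar zu$, where $\epsilon$ is the root number of $\xi$. Since the conductor exponent is $2$, the number $\epsilon$ is a value of $\xi$ times a value of the additive character on $\frac13\mathcal O_v$. So $\epsilon^3=1$.

The eigenvalues of convolution by this function on $R$ are therefore $9u$, $3$ and $0$. Thus
\[
\|\sS\|=3^{5/3}\Big(\frac{2\pi}{\sqrt3}\Big)^{1/3}\frac{\Gamma(1/3)}{\Gamma(2/3)}=\frac{3(2\pi)^{4/3}}{\Gamma(2/3)^2},
\]
and Theorems \ref{thm:main} and \ref{thm:constant} give the result.
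\end{proof}

\end{document}
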